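# Simple Auctions for Correlated Subadditive Buyers and Dependent Items

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study revenue maximization with many items and many subadditive buyers whose values are dependent. Suppose items are independent but buyers are arbitrarily correlated. Then the better of two deterministic dominant-strategy mechanisms earns a constant fraction of the optimal dominant-strategy revenue. The two mechanisms are an item-by-item lookahead auction and VCG with entry fees. If items are dependent through a Markov random field of weighted degree $\Delta$, a weighted version gives an $O(1+\Delta)$-approximation. We prove a matching lower bound against all deterministic mechanisms, already for one unit-demand buyer.

## 1. Introduction

Cai and Zhao [CZ] showed that simple mechanisms approximate the optimal revenue when the signals of all buyer–item pairs are independent. We ask how much dependence such a theorem can tolerate. Unrestricted dependence across items rules out any guarantee [BCKW, HN]. The best previous results that I know are the following.

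- **Correlated buyers.** Ronen's lookahead auction is a 2-approximation for one item [R], and it extends to single-parameter matroid settings [CFK]. Yao [Y] gave a constant for many independent items and *additive* buyers. I know of no constant beyond additive buyers, even for unit demand.
- **Dependent items.** For *one* additive or unit-demand buyer whose values form a Markov random field of weighted degree $\Delta$, Cai and Oikonomou [CO] gave an $e^{O(\Delta)}$-approximation. They proved a lower bound of $\Omega(\Delta^{1/7})$ and asked for the gap to be closed. Livanos, Patton and Singla [LPS] improved the upper bound to $O(1+\Delta)$ for one subadditive buyer, leaving a polynomial gap.
- **Full independence.** For many subadditive buyers, the best dominant-strategy guarantee is $O(\log\log m)$ for $m$ items [DKL]. Cai, Chen and Wu [CCW] obtain a constant at Bayes–Nash equilibria of non-truthful auctions.

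**What is new.** We extend the guarantees of Ronen and Yao to all subadditive valuations. We extend the $O(1+\Delta)$ bound from one buyer to any number of buyers, who may also be correlated. We close the gap of [CO] by proving an $\Omega(\Delta)$ lower bound. As a by-product, the dominant-strategy guarantee under full independence improves from $O(\log\log m)$ to a constant.

**Approach.** We use the key idea of [CZ]: separate each buyer's favorite item, truncate the other values, and collect the truncated welfare through prices and entry fees, using Talagrand's inequality.

In [CZ] the prices are additive, so that utility is subadditive. We observe that the concentration argument works for arbitrary bundle prices if we lose a factor of two in the price. We can therefore use VCG prices, which need no independence between buyers.

The remaining difficulty is that VCG optimizes the true valuations rather than the truncated ones. An exchange argument in Section 5 handles this.

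## 2. Model and results

There are $n$ buyers and $m$ items. Buyer $i$ has a signal $t_{ij}$, from a finite set, for each item $j$. Her type is the row $t_i$ of the matrix $t$.

Following [RW], a *valuation* $g(y,S)$ is monotone and subadditive in $S$, vanishes on $\emptyset$, and depends on $y$ only through $(y_j)_{j\in S}$. Each buyer has a valuation and quasilinear utility. Write $v_i(S)=v_i(t_i,S)$ and $V_{ij}=v_i(\{j\})$.

A random vector $y$ on a finite product set is a **$\Delta$-field** if
$$\Pr[y=x]\propto\prod_j w_j(x_j)\,\exp\Big(\sum_e\psi_e(x_e)\Big),\qquad \Big|\sum_{e\ni j}\psi_e(x_e)\Big|\le\Delta\ \text{ for all } j,x.$$
Here $w_j\ge0$, and $e$ ranges over sets of coordinates. This is the model of [CO, LPS]. The case $\Delta=0$ is independence. We treat two settings.

- **Model A (correlated buyers).** The $m$ columns of $t$ form a $\Delta$-field. Dependence within a column is arbitrary. $\mathrm{OPT}$ is the optimal revenue of randomized, dominant-strategy incentive compatible (DSIC), ex-post individually rational (IR) mechanisms. Both constraints need only hold in expectation over the mechanism's coins.
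- **Model B (independent buyers).** The rows are independent, and each is a $\Delta$-field. $\mathrm{OPT}$ is the optimal revenue of randomized, Bayesian incentive compatible, interim IR mechanisms.

The dominant-strategy benchmark is necessary in Model A. With correlated buyers, Bayesian mechanisms can beat all DSIC mechanisms by an unbounded factor, even for one item [FLLT].

### The two mechanisms

**Lookahead auction.** Fix handicaps $h_{ij}\ge0$, and let
$$b_{ij}=h_{ij}+\max_{k\ne i}(V_{kj}-h_{kj})^+ ,$$
where an empty maximum is $0$. Buyer $i$ *leads* item $j$ if $V_{ij}>b_{ij}$. Each item has at most one leader.

Buyer $i$ is offered item prices $\pi_{ij}(t_{-i})\in(b_{ij},\infty]$. She receives a utility-maximizing bundle, nonempty if possible. By subadditivity this bundle contains only items with $V_{ij}\ge\pi_{ij}$, so the allocation is feasible.

**Weighted VCG with entry fees.** Fix $\lambda_i\ge1$, and choose an allocation $(S_i)$ maximizing $\sum_i v_i(S_i)/\lambda_i$. Let $W_{-i}(A)$ be the maximum of $\sum_{k\neq i}v_k(A_k)/\lambda_k$ over allocations $(A_k)_{k\ne i}$ of $A$. Put
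$$P_i(S)=W_{-i}([m])-W_{-i}([m]\setminus S)\ge0 .$$
Then $S_i$ maximizes $v_i(S)-\lambda_iP_i(S)$.

Buyer $i$ has an entry fee that depends only on $t_{-i}$. If $v_i(S_i)-\lambda_iP_i(S_i)$ is at least the fee, she receives $S_i$ and pays $\lambda_iP_i(S_i)$ plus the fee. Otherwise she receives nothing and pays nothing.

In both mechanisms each buyer gets her best option from a menu that does not depend on her report and allows her to leave. So both are deterministic, DSIC and ex-post IR.

Let $\mathrm{LA}$ and $\mathrm{EF}$ be the suprema of revenue over the two classes. Let $\mathrm{EF}_1$ be the supremum for ordinary VCG with entry fees, where all $\lambda_i=1$. Our proofs choose parameters at random, and the resulting expected revenue is at most the corresponding supremum.

**Theorem 1.** In both models, if $\Delta=0$, then $\mathrm{OPT}\le 259\,\mathrm{LA}+32\,\mathrm{EF}_1$.

**Theorem 2.** In both models, $\mathrm{OPT}\le O(1+\Delta)\cdot\max\{\mathrm{LA},\mathrm{EF}\}$, with an absolute implied constant.

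**Theorem 3.** For every sufficiently large $\Delta$, there is a $\Delta$-field of item values for one unit-demand buyer on which $\mathrm{OPT}$ is $\Omega(\Delta)$ times the revenue of the best deterministic mechanism. For an additive buyer with the same values, $\mathrm{OPT}$ is $\Omega(\Delta)$ times the better of selling separately and selling the grand bundle.

## 3. Tools

Put $K=\lceil e^{4\Delta}\rceil$. We condition only on signal events of positive probability. We use three facts.

- **(F1)** A $\Delta$-field conditioned on a product event is a $\Delta$-field, since only the $w_j$ change. In particular, in both models $t_i$ is a $\Delta$-field given $t_{-i}$.
- **(F2)** If $y$ is a $\Delta$-field and $E,E'$ are events about $y_{-j}$, then $\Pr[y_j=a\mid E]\le K\Pr[y_j=a\mid E']$. Indeed, both probabilities are within a factor $e^{2\Delta}$ of $w_j(a)/\sum_{a'}w_j(a')$.
- **(F3)** In either model, fix the entries of column $j$ other than $t_{ij}$, and restrict $t_{ij}$ to any set. Conditioning further on either of two events about the other columns gives two laws of $t_{ij}$ that agree within a factor $K$. This follows from (F1) and (F2), applied to the columns in Model A and to the entries in Model B.

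We also use two published results.

**Myerson [M].** For one buyer and one item, no incentive compatible, IR mechanism earns more than the best posted price.

**Talagrand [T, Theorem 3.1.1, with $q=2$].** Let $x$ have independent coordinates, let $\Pr[x\in A]>0$, and define
$$d(x)=\min_{x',x''\in A}|\{j:x_j\notin\{x'_j,x''_j\}\}|.$$
Then $\mathbb E\,2^{d(x)}\le\Pr[x\in A]^{-2}$.

Our first lemma adapts the concentration argument of [S, RW, CZ] to arbitrary bundle prices. We write $\|U\|_2=(\mathbb EU^2)^{1/2}$.

**Lemma 1.** Let $g$ be a valuation whose singleton values are at most $\beta$. Let $P$ be any set function with $P(\emptyset)=0$, and put $U_z(y)=\max_S\{g(y,S)-zP(S)\}$.

(a) If $x$ has independent coordinates and $\Pr[U_z(x)\le a]\ge\frac12$, then $U_{2z}(x)\le2a+\beta d(x)$ for a function $d\ge0$ with $\mathbb E d\le2$ and $\|d\|_2\le3$.

(b) If $y$ is a $\Delta$-field, then $\|U_{2K^2}(y)\|_2\le4K^2\,\mathbb EU_1(y)+3K\beta$.

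*Proof.* (a) Apply Talagrand's inequality to $A=\{U_z\le a\}$, and let $x',x''$ attain $d(x)$. Split any set $S$ into the coordinates where $x$ agrees with $x'$, the remaining ones where it agrees with $x''$, and at most $d(x)$ others. This gives
$$g(x,S)\le g(x',S)+g(x'',S)+\beta d(x)\le2zP(S)+2a+\beta d(x).$$
The moment bounds follow from $\mathbb E2^d\le4$, Jensen's inequality, and $d^2\le2\cdot2^d$.

(b) Let $x$ have independent coordinates with the same marginals as $y$. We claim that $y$ can be coupled with $K$ copies $x^1,\dots,x^K$ of $x$, not necessarily independent, so that each $y_j$ equals some $x^\ell_j$. We claim the same with the roles of $x$ and $y$ exchanged.

This is trivial for $K=1$. Otherwise, build the coordinates in order. Let $\alpha$ be the law of the next coordinate of the vector to be covered, given its past. Let $\nu_\ell$ be the required law of the next coordinate of copy $\ell$, given its own past. In both directions, (F2) gives $\alpha\le K\nu_\ell$.

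Draw the coordinate from $\alpha$ and give it to one uniformly random copy. Each other copy $\ell$ draws from $(K\nu_\ell-\alpha)/(K-1)$. The coordinate of copy $\ell$ then has conditional law $\alpha/K+(K\nu_\ell-\alpha)/K=\nu_\ell$. This proves the claim.

Under this coupling, subadditivity gives $U_{Kz}(y)\le\sum_\ell U_z(x^\ell)$, and likewise with $x$ and $y$ exchanged. With $\mu=\mathbb EU_1(y)$, we get
$$\mathbb EU_K(x)\le K\mu,\qquad \|U_{2K^2}(y)\|_2\le K\|U_{2K}(x)\|_2 .$$
By Markov's inequality, (a) applies with $z=K$ and $a=2K\mu$. Hence $\|U_{2K}(x)\|_2\le4K\mu+3\beta$. ∎

The second lemma separates the favorite item, as in [CZ]. We prove it by halving prices, as in [LPS]. Its last term involves the original allocation, so it can later be summed over buyers.

**Lemma 2.** Consider one buyer with valuation $v$ whose type $y$ is a $\Delta$-field. Fix thresholds $b_j\ge0$, and define
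$$J=\{j:v(y,\{j\})>b_j\},\qquad Y_j=v(y,\{j\})\mathbf 1[j\in J],$$
$$q_j=\Pr[j\in J],\qquad r_j=\max_{x>0}x\Pr[Y_j\ge x].$$
An incentive compatible, IR mechanism that allocates the random bundle $S$ has revenue at most
$$2\sum_jr_j+2K\sum_{j\ne k}r_jq_k+2\,\mathbb E\,v(y,S\setminus J).$$

*Proof.* View the mechanism as a finite menu that includes the null option. Option $o$ has price $\mathrm{pay}(o)$ and contains item $j$ with probability $x_j(o)$. For $a>0$, let $o_j(a)$ maximize $a\,x_j(o)-\mathrm{pay}(o)/2$.

If $J=\emptyset$, then IR bounds the payment by the expected value of $S=S\setminus J$.

Otherwise, let $j^*$ be the first index maximizing $Y_j$. Consider a type with $j^*=j$ and $Y_j=a$. Let $o$ be the option she chooses, let $o'=o_j(a)$, and let $c$ be her expected value for $S\setminus\{j\}$ under $o$. Subadditivity, incentive compatibility and monotonicity give
$$a\,x_j(o)+c-\mathrm{pay}(o)\ge a\,x_j(o')-\mathrm{pay}(o').$$
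Adding $a\,x_j(o')-\mathrm{pay}(o')/2\ge a\,x_j(o)-\mathrm{pay}(o)/2$ yields
$$\mathrm{pay}(o)\le\mathrm{pay}(o')+2c.$$

The rule $a\mapsto o_j(a)$, at half prices, is an incentive compatible, IR single-item mechanism. Myerson's theorem, applied conditionally on $j^*=j$, gives $\mathbb E[\mathrm{pay}(o')\mathbf 1[j^*=j]]\le2r_j$.

Finally,
$$v(y,S\setminus\{j^*\})\le v(y,S\setminus J)+\sum_{j\ne k}Y_k\mathbf 1[Y_j\ge Y_k].$$
By (F2), $Y_k\Pr[Y_j\ge Y_k\mid y_k]\le Kr_j\mathbf 1[k\in J]$. Taking expectations proves the lemma. ∎

## 4. Handicaps and the benchmark

Let $\varepsilon=1/(4K^5)$. Fix $\gamma>0$, which will tend to zero at the end. To remove ties, draw $\xi_{ij}$ independently and uniformly from $[0,\gamma]$. We use the handicaps
$$h_{ij}=\tau_i+p_j+\xi_{ij},$$
with constants $\tau_i,p_j\ge0$ chosen in Lemma 3.

Let $J_i$ be the set of items that $i$ leads. Let $\mathcal F_i$ denote the information $(t_{-i},\xi)$. Define
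$$Y_{ij}=V_{ij}\mathbf 1[j\in J_i],\qquad q_{ij}=\Pr[j\in J_i\mid\mathcal F_i],\qquad r_{ij}=\max_{x>0}x\Pr[Y_{ij}\ge x\mid\mathcal F_i],$$
$$R=\sum_{i,j}\mathbb Er_{ij},\qquad Q=\sum_i\sum_{j\ne k}\mathbb E[r_{ij}q_{ik}].$$
Let $s_j$ be $p_j$ plus the second largest of the numbers $(V_{ij}-h_{ij})^+$, $i\in[n]$. If $n=1$, let $s_j=p_j$. Put
$$c_j=2(s_j+\gamma),\qquad c(S)=\sum_{j\in S}c_j,\qquad C=\mathbb E\,c([m]).$$

We choose the handicaps by an ex-ante balancing condition, in the spirit of [CM, CZ].

**Lemma 3.** The constants $\tau_i,p_j$ can be chosen so that
$$Q\le\frac{R}{4K^3},\qquad 4\varepsilon\sum_i\tau_i+C\le8R+2m\gamma,\qquad R\le\tfrac43\mathrm{LA}.$$

*Proof.* We have $r_{ij}\ge b_{ij}q_{ij}$. If $i$ leads $j$, then $b_{ij}\ge\tau_i+s_j$. Almost surely, item $j$ has a leader whenever $s_j>p_j$. Therefore
$$R\ge\sum_{i,j}(\tau_i+p_j)\Pr[j\in J_i]+\sum_j\mathbb E[s_j-p_j].\tag{1}$$
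For the first two claims it suffices to show
$$Q\le K^2\varepsilon R\qquad\text{and}\qquad 2\varepsilon\sum_i\tau_i+\sum_j\mathbb Es_j\le4R.$$
The two functions minimized below are continuous and coercive on the nonnegative orthant. They can be differentiated under the expectation, because the integrands are Lipschitz and ties have probability zero.

*Model A.* Set $p=0$, and let $\tau\ge0$ minimize
$$\varepsilon\sum_i\tau_i+\sum_j\mathbb E\max_i(V_{ij}-h_{ij})^+.$$
The optimality conditions give $\sum_j\Pr[j\in J_i]\le\varepsilon$, with equality if $\tau_i>0$. So (1) gives $R\ge\varepsilon\sum_i\tau_i+\sum_j\mathbb Es_j$.

Define $r^\circ_{ij}$ like $r_{ij}$, but conditioning only on $\xi$ and $(t_{i'j})_{i'\ne i}$. Then $r_{ij}\le Kr^\circ_{ij}$ by (F3), and $\mathbb Er^\circ_{ij}\le\mathbb Er_{ij}$ by Jensen's inequality. Moreover, $r^\circ_{ij}$ depends only on column $j$ of $(t,\xi)$, and the event $k\in J_i$ depends only on column $k$. For $k\ne j$, (F2) therefore gives
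$$\mathbb E[r_{ij}q_{ik}]=\mathbb E[r_{ij}\mathbf 1[k\in J_i]]\le K\,\mathbb E[r^\circ_{ij}\mathbf 1[k\in J_i]]\le K^2\,\mathbb E[r_{ij}]\Pr[k\in J_i].$$
Summing gives $Q\le K^2\varepsilon R$.

*Model B.* Let $(\tau,p)\ge0$ minimize
$$\varepsilon\sum_i\tau_i+\tfrac12\sum_jp_j+\sum_{i,j}\mathbb E(V_{ij}-h_{ij})^+.$$
With $e_{ij}=\Pr[V_{ij}>h_{ij}]$, the optimality conditions give
$$\sum_je_{ij}\le\varepsilon,\qquad\sum_ie_{ij}\le\tfrac12,\qquad\sum_{i,j}(\tau_i+p_j)e_{ij}=\varepsilon\sum_i\tau_i+\tfrac12\sum_jp_j .$$
The event $b_{ij}=h_{ij}$ is independent of row $i$ of $(t,\xi)$, and it has probability at least $\frac12$ by a union bound. So $\Pr[j\in J_i]\ge e_{ij}/2$, and (1) gives $4R\ge2\varepsilon\sum_i\tau_i+\sum_j\mathbb Es_j$.

Also, $q_{ik}\le\bar q_{ik}:=\Pr[V_{ik}>h_{ik}\mid\xi_{ik}]$. For $k\ne j$, the variable $\bar q_{ik}$ is independent of $r_{ij}$, and its mean is $e_{ik}$. Hence $Q\le\varepsilon R$.

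*The last claim.* Let $\pi_{ij}$ be a value of $Y_{ij}$ attaining $r_{ij}$, or $\infty$ if $q_{ij}=0$. Then $\pi_{ij}>b_{ij}$. Buyer $i$ buys $j$ whenever $Y_{ij}\ge\pi_{ij}$ and she leads no other item. By (F2) and a union bound, the expected revenue is at least $R-KQ\ge\frac34R$. ∎

Fix these handicaps from now on. Define the **core valuation**
$$\hat v_i(S)=v_i\big(\{j\in S:V_{ij}\le\min(b_{ij},2\tau_i)\}\big).$$
Given $\mathcal F_i$, this is a valuation in $t_i$ with singleton values at most $2\tau_i$, and $\hat v_i\le v_i$. Let $\widehat W$ be the expected maximum of $\sum_i\hat v_i(S_i)$ over allocations.

If $j\notin J_i$, then $V_{ij}\le\tau_i+s_j+\gamma$. If also $V_{ij}>2\tau_i$, this implies $V_{ij}\le c_j$. So for every $S$,
$$v_i(S)\le\hat v_i(S)+c(S)+v_i(S\cap J_i).\tag{2}$$

**Lemma 4.** $\mathrm{OPT}\le5R+2C+2\widehat W$.

*Proof.* Take any mechanism in the benchmark class, with allocation $(S_i)$. By (2), $\mathbb E\sum_iv_i(S_i\setminus J_i)\le\widehat W+C$.

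In Model A, apply Lemma 2 to each buyer $i$ given $\mathcal F_i$, with thresholds $b_{ij}$. The revenue is at most $2R+2KQ+2(\widehat W+C)$, and $2KQ\le R/2$.

In Model B, fix $\xi$ and apply Lemma 2 to each buyer's interim menu, with thresholds $h_{ij}$. The set $J$ in that lemma contains $J_i$, so the last terms again total at most $2(\widehat W+C)$.

Let $\bar r_{ij}$ be the quantity $r_j$ in this application. It depends only on $\xi_{ij}$, so it is independent of $\bar q_{ik}$ for $k\neq j$. It equals $r_{ij}$ on the event $b_{ij}=h_{ij}$, which is independent of $\xi_{ij}$ and has probability at least $\frac12$. Thus $\mathbb E\bar r_{ij}\le2\,\mathbb Er_{ij}$. The first two terms therefore total at most $2(1+K\varepsilon)\cdot2R\le5R$ in expectation. ∎

## 5. VCG retains the core

Very large values of leaders could displace the core allocation in VCG. To control this, we hide the leaders' signals. Let
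$$Z=\big(\xi,\ (J_i)_i,\ (t_{ij})_{i,\ j\notin J_i}\big).$$
The core valuations are determined by $Z$. So we may fix an allocation $(\widehat S_i)$, determined by $Z$, that maximizes $\sum_i\hat v_i(\widehat S_i)$.

For fixed $\xi$, conditioning on $Z$ fixes all non-leading entries and restricts each leading entry to $\{V_{ij}>b_{ij}\}$. This is a product event. By (F1), the leading entries form a $\Delta$-field given $Z$.

For $j\in J_i$, let $\rho_j=\max_{x>0}x\Pr[V_{ij}\ge x\mid Z]$. Define buyer $i$'s **outliers** and her remaining leading value by
$$O_i=\{j\in J_i:V_{ij}>4K|J_i|\rho_j\},\qquad X_i=\sum_{j\in J_i\setminus O_i}V_{ij}.$$
Put $X=\sum_i\mathbb EX_i$. For $j\in J_i$, (F2) gives
$$\Pr[j\in O_i\mid Z,\text{ all other columns}]\le\frac1{4|J_i|}.\tag{3}$$
Given $Z$, the rows $t_{-i}$ reveal only entries in columns outside $J_i$. A union bound gives
$$\Pr[O_i=\emptyset\mid Z,t_{-i}]\ge\tfrac34.\tag{4}$$
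Also, (2) implies
$$v_i(S)\le\hat v_i(S)+c(S)+X_i+v_i(O_i).\tag{5}$$

**Lemma 5.** $X\le(2+\ln(4K^2))R$.

*Proof.* Condition on $\mathcal F_i$, and ignore items with $q_{ij}=0$. For $j\in J_i$, (F3) gives
$$\Pr[V_{ij}\ge x\mid Z]\le K\Pr[V_{ij}\ge x\mid\mathcal F_i,\ j\in J_i].$$
Hence $\rho_j\le Kr_{ij}/q_{ij}$. With $\theta=4K^2r_{ij}/q_{ij}$, the contribution of $j$ to $X_i$ is at most
$$\min(Y_{ij},\theta)+\theta\,(|J_i|-1)\mathbf 1[j\in J_i].$$
The first term has conditional mean at most
$$\int_0^\theta\min(q_{ij},r_{ij}/x)\,dx=r_{ij}(1+\ln(4K^2)).$$
By (F2), the second has conditional mean at most $\theta Kq_{ij}\sum_{k\ne j}q_{ik}=4K^3r_{ij}\sum_{k\ne j}q_{ik}$. Take expectations, sum, and use $4K^3Q\le R$. ∎

**Lemma 6.** For any fixed weights $\lambda_i\ge1$, the weighted VCG allocation $(S_i)$ for the true valuations satisfies
$$\mathbb E\sum_i\hat v_i(S_i)\ge\frac38\sum_i\frac{\mathbb E\,\hat v_i(\widehat S_i)}{\lambda_i}-X-C.$$

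*Proof.* Let $O=\bigcup_iO_i$. Consider the allocation that gives $O_i$ to buyer $i$ if $O_i\ne\emptyset$, and gives her $\widehat S_i\setminus O$ otherwise. It is feasible. By optimality of $(S_i)$,
$$\sum_i\frac{v_i(S_i)}{\lambda_i}\ge\sum_i\frac{v_i(O_i)+\mathbf 1[O_i=\emptyset]\,\hat v_i(\widehat S_i\setminus O)}{\lambda_i}.$$
Apply (5) on the left. The terms $v_i(O_i)/\lambda_i$ cancel. Since $\lambda_i\ge1$, we obtain
$$\sum_i\big(\hat v_i(S_i)+c(S_i)+X_i\big)\ge\sum_i\frac{\mathbf 1[O_i=\emptyset]\ \hat v_i\big(\widehat S_i\setminus\bigcup_{k\ne i}O_k\big)}{\lambda_i}.$$
The core value on the right is determined by $(Z,t_{-i})$. By (4) and monotonicity, the $i$th numerator has mean at least $\frac34\mathbb E\,\hat v_i(\widehat S_i\setminus O)$.

Now condition on $Z$ and reveal the columns in order. By (3), each belongs to $O$ with conditional probability at most $\frac12$. So $O$ can be coupled to lie inside a uniformly random set $H\subseteq[m]$. By symmetry and subadditivity,
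$$\mathbb E_H\,\hat v_i(\widehat S_i\setminus H)=\tfrac12\,\mathbb E_H\big[\hat v_i(\widehat S_i\setminus H)+\hat v_i(\widehat S_i\cap H)\big]\ge\tfrac12\hat v_i(\widehat S_i).$$
Combining these bounds with $\mathbb E\sum_ic(S_i)\le C$ proves the lemma. ∎

## 6. Collecting the core

For $z\ge1$, define
$$u_i(z)=\max_S\{v_i(S)-zP_i(S)\},\qquad\hat u_i(z)=\max_S\{\hat v_i(S)-zP_i(S)\}.$$
Both functions are nonnegative and nonincreasing, and $\hat u_i\le u_i$. The prices $P_i$ depend only on $(t_{-i},\lambda_{-i})$.

### Proof of Theorem 1

Here $K=1$ and $\varepsilon=\frac14$. Take all $\lambda_i=1$. Running VCG without fees shows that $\sum_i\mathbb EP_i(S_i)\le\mathrm{EF}_1$.

Let $a_i$ be a median of $u_i(1)$ given $t_{-i}$. Using $a_i$ as the fee shows that $\sum_i\mathbb Ea_i\le2\,\mathrm{EF}_1$.

Given $\mathcal F_i$, the coordinates of $t_i$ are independent, and $\hat u_i(1)\le a_i$ with probability at least $\frac12$. Lemma 1(a) gives $\mathbb E\hat u_i(2)\le2\,\mathbb Ea_i+4\tau_i$. Since $\hat v_i(S_i)\le2P_i(S_i)+\hat u_i(2)$, Lemma 6 yields
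$$\tfrac38\widehat W\le6\,\mathrm{EF}_1+4\sum_i\tau_i+X+C.$$
Lemma 3 gives $\sum_i\tau_i+C\le8R+2m\gamma$, and Lemma 5 gives $X\le3.39R$. By Lemma 4,
$$\mathrm{OPT}\le32\,\mathrm{EF}_1+5R+\tfrac{16}3X+\tfrac{64}3\Big(\sum_i\tau_i+C\Big)\le32\,\mathrm{EF}_1+194R+43m\gamma .$$
Use $R\le\frac43\mathrm{LA}$ and let $\gamma\to0$. ∎

### Proof of Theorem 2

Lemma 1(b) controls utility only after prices are multiplied by $\Lambda=2K^2$. We cover the range $[1,\Lambda]$ by random price scaling, an idea from [BBM, CTT]. Scaling through the VCG weights keeps the allocation feasible.

Draw the $\lambda_i$ independently of each other and of $(t,\xi)$. With probability $\frac13$ each, $\lambda_i$ equals $1$, equals $\Lambda$, or is drawn with density $1/(z\ln\Lambda)$ on $[1,\Lambda]$. Put $M=\sum_i\mathbb E\hat u_i(1)$.

We have $\mathbb E[1/\lambda_i]\ge\frac13$ and $\hat v_i(S_i)\le\lambda_iP_i(S_i)+\hat u_i(1)$. So Lemma 6 gives
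$$\tfrac18\widehat W\le\mathrm{EF}+M+X+C.\tag{6}$$
It remains to bound $M$.

*Step 1: VCG payments.* The function $u_i$ is a maximum of finitely many affine functions. For all but finitely many values of $\lambda_i$, buyer $i$'s payment without fees is therefore $-\lambda_iu_i'(\lambda_i)$. Integrating against the density above gives
$$\sum_i\mathbb E[u_i(1)-u_i(\Lambda)]\le3\ln\Lambda\cdot\mathrm{EF}.\tag{7}$$

*Step 2: entry fees.* Let $f_i=\max_{a\ge0}a\Pr[u_i(1)\ge a\mid t_{-i},\lambda_{-i}]$. Charging the maximizing fee whenever $\lambda_i=1$ shows that $\sum_i\mathbb Ef_i\le3\,\mathrm{EF}$.

Condition on $(\mathcal F_i,\lambda_{-i})$, and let $\mu$ be the conditional mean of $\hat u_i(1)$. By Lemma 1(b),
$$\|\hat u_i(\Lambda)\|_2\le B:=4K^2\mu+6K\tau_i.$$
Since $\hat u_i(\Lambda)\le u_i(1)$, we have
$$\Pr[\hat u_i(\Lambda)\ge x]\le\min\{1,\ f_i/x,\ B^2/x^2\}.$$
Let $\delta=1/(48K^6)$. Integrate this bound, splitting the range at $\delta B$ and $B/\delta$; the case $B=0$ is trivial. The conditional mean of $\hat u_i(\Lambda)$ is at most
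$$2\delta B+2f_i\ln(1/\delta)\le\mu/6+\varepsilon\tau_i+2f_i\ln(1/\delta).$$
Consequently,
$$\sum_i\mathbb E\hat u_i(\Lambda)\le\tfrac16M+\varepsilon\sum_i\tau_i+6\ln(1/\delta)\,\mathrm{EF}.\tag{8}$$

*Step 3: combining.* Let $S_i'$ be buyer $i$'s VCG bundle when $\lambda_i$ is replaced by $\Lambda$. Then $c(S_i')$ does not depend on $\lambda_i$, and $S_i'=S_i$ when $\lambda_i=\Lambda$. Hence
$$\sum_i\mathbb Ec(S_i')\le3\sum_i\mathbb Ec(S_i)\le3C.$$
When $O_i=\emptyset$, (5) gives $u_i(\Lambda)\le\hat u_i(\Lambda)+c(S_i')+X_i$. Therefore
$$\mathbf 1[O_i=\emptyset]\,\hat u_i(1)\le[u_i(1)-u_i(\Lambda)]+\hat u_i(\Lambda)+c(S_i')+X_i .$$
The value $\hat u_i(1)$ is determined by $(Z,t_{-i},\lambda)$. By (4), the left side has mean at least $\frac34\mathbb E\hat u_i(1)$. Summing over $i$ and using (7) and (8), we get
$$\tfrac7{12}M\le\big(3\ln\Lambda+6\ln(1/\delta)\big)\mathrm{EF}+\varepsilon\sum_i\tau_i+3C+X.$$

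Since $\ln(2K)=O(1+\Delta)$, Lemmas 3 and 5 now bound each of $M$, $X$, $C$ and $R$ by $O(1+\Delta)(\mathrm{LA}+\mathrm{EF})+O(m\gamma)$. Substitute these bounds into (6) and Lemma 4, and let $\gamma\to0$. ∎

## 7. The lower bound: proof of Theorem 3

We use lotteries over nearly disjoint sets, as in [BCKW]. Our sets have size two, which keeps the distribution within a factor $2^{O(L)}$ of a product distribution while the revenue gap is $\Omega(L)$.

**A coloring.** Let $L\ge2$, $m=2L^4+1$ and $N=\binom m2$. Color the edges of the complete graph on the items with colors $1,\dots,L$ so that:

1. for every $U\subseteq[m]$ and every color, the number of edges of that color inside $U$ is within $N/L^2$ of $\binom{|U|}2/L$;
2. every item meets at most $2(m-1)/L$ edges of each color.

Such a coloring exists. By Hoeffding's inequality, a uniformly random coloring fails with probability at most $2L\,2^me^{-2m}+mLe^{-4L^2}<1$.

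**The distribution.** Define a distribution $H$ on value vectors as follows. For each edge of color $\ell$, with probability $2^{-\ell}L/(2N)$, its two endpoints have value $2^\ell$ and all other items have value $0$. By property 1, color $\ell$ has total mass at most $2^{-\ell}$. Put the remaining mass on the zero vector.

Let $\alpha=2^{-L}/m$. Let $G$ be the product distribution in which each item takes each value $2^\ell$, $1\le\ell\le L$, with probability $\alpha/L$, and is $0$ otherwise. Under $G$ the expected sum of the values is at most $1$. So no IR mechanism earns more than $1$ under $G$.

Our instance is $D=(G+H)/2$. Each vector in the support of $H$ has $G$-probability at least $(\alpha/L)^2/2$. Hence
$$\tfrac12\le D/G\le1+(Lm2^L)^2.$$
So $D$ is an $O(L)$-field, with the single interaction potential $\psi=\ln(D/G)$.

**Lotteries earn at least $L/8$.** For each edge of color $\ell$, offer a uniformly random endpoint at price $2^{\ell-1}$. The type belonging to this edge gets utility $2^{\ell-1}$ from her own lottery. Every other lottery has value at most $2^{\ell-1}$ to her and has a positive price. So she buys her own. The revenue is $L/4$ under $H$, and at least $L/8$ under $D$. This holds for both unit-demand and additive buyers.

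**Deterministic mechanisms earn at most $3/2$ from a unit-demand buyer.** Let $\pi_j$ be the least price of a menu option containing $j$, or $\infty$ if there is none. For an edge $e=\{a,b\}$, let $z_e=\min(\pi_a,\pi_b)$. Define $g_\ell(z)=2^{-\ell}z$ for $0\le z\le2^\ell$, and $g_\ell(z)=0$ otherwise. If $e$ has color $\ell$, its type pays at most $2^\ell g_\ell(z_e)$.

For $0<x\le1$, the edges with $g_\ell(z_e)\ge x$ are those inside $\{j:\pi_j\ge x2^\ell\}$ but not inside $\{j:\pi_j>2^\ell\}$. Apply property 1 to both sets and integrate over $x$:
$$\sum_{e\text{ of color }\ell}g_\ell(z_e)\le\frac1L\sum_eg_\ell(z_e)+\frac{2N}{L^2}.$$
Since $\sum_\ell g_\ell(z)\le2$ for every $z$, the revenue under $H$ is at most
$$\frac L{2N}\Big(\frac{2N}L+\frac{2N}L\Big)=2.$$
Under $D$ it is at most $3/2$.

**Selling separately or as a bundle earns at most $5/2$ from an additive buyer.** Under $H$, property 2 shows that an item has value at least $2^\ell$ with probability at most $2^{2-\ell}/m$. So item prices earn at most $4$ in total. The grand bundle has value at least $2^{\ell+1}$ with probability at most $2^{1-\ell}$, so a bundle price also earns at most $4$. Under $D$, both revenues are at most $5/2$.

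Taking $L$ to be a sufficiently small constant multiple of $\Delta$, rounded down, proves the theorem. ∎

## 8. Scope

Theorems 2 and 3 show that, in both models, the worst-case ratio between $\mathrm{OPT}$ and the best deterministic DSIC revenue is $\Theta(1+\Delta)$. The upper bounds are existence results for finite type spaces. They make no claim of computational efficiency, since VCG requires exact welfare maximization. The lower bound uses a hyperedge potential, as the model of [CO, LPS] permits. It does not address fields with only pairwise potentials.

## References

- [BBM] M.-F. Balcan, A. Blum, Y. Mansour. Item pricing for revenue maximization. EC 2008.
- [BCKW] P. Briest, S. Chawla, R. Kleinberg, S. M. Weinberg. Pricing lotteries. J. Econ. Theory, 2015.
- [CCW] Y. Cai, Z. Chen, J. Wu. Simultaneous auctions are approximately revenue-optimal for subadditive bidders. FOCS 2023. arXiv:2310.07977.
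- [CFK] S. Chawla, H. Fu, A. Karlin. Approximate revenue maximization in interdependent value settings. EC 2014. arXiv:1408.4424.
- [CM] S. Chawla, J. B. Miller. Mechanism design for subadditive agents via an ex ante relaxation. EC 2016.
- [CO] Y. Cai, A. Oikonomou. On simple mechanisms for dependent items. EC 2021. arXiv:2106.10814.
- [CTT] S. Chawla, Y. Teng, C. Tzamos. Buy-many mechanisms are not much better than item pricing. EC 2019.
- [CZ] Y. Cai, M. Zhao. Simple mechanisms for subadditive buyers via duality. STOC 2017. arXiv:1611.06910.
- [DKL] P. Dütting, T. Kesselheim, B. Lucier. An $O(\log\log m)$ prophet inequality for subadditive combinatorial auctions. FOCS 2020.
- [FLLT] H. Fu, C. Liaw, P. Lu, Z. G. Tang. The value of information concealment. SODA 2018. arXiv:1707.05875.
- [HN] S. Hart, N. Nisan. Selling multiple correlated goods: revenue maximization and menu-size complexity. J. Econ. Theory, 2019.
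- [LPS] V. Livanos, K. Patton, S. Singla. Improved mechanisms and prophet inequalities for graphical dependencies. EC 2024. arXiv:2406.05077.
- [M] R. Myerson. Optimal auction design. Math. Oper. Res., 1981.
- [R] A. Ronen. On approximating optimal auctions. EC 2001.
- [RW] A. Rubinstein, S. M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. EC 2015.
- [S] G. Schechtman. Concentration, results and applications. Handbook of the Geometry of Banach Spaces, vol. 2, 2003.
- [T] M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. Publ. Math. IHÉS 81, 1995.
- [Y] A. C.-C. Yao. An $n$-to-1 bidder reduction for multi-item auctions and its applications. SODA 2015. arXiv:1406.3278.
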